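\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{hyp}{Hypothesis}
\newtheorem{cor}{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\de}{{\rm d}}

\begin{document}

\title{\bf Melnikov theory beyond all orders: splitting of separatrices\\
for all but isolated values of the parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the separatrices which a time-periodic perturbation of size $\e$
creates at a resonance, in systems with one degree of freedom. Their splitting
is not seen at any order of perturbation theory. We prove that the equation
$\ddot x=\e\,\nu(t)U'(x)$, where $U$ is any non-constant analytic periodic
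potential and $\nu$ is any non-constant non-negative periodic function or measure,
has split separatrices, positive topological entropy and exponentially many
subharmonic solutions for all $\e>0$, except at most finitely many values or a
sequence tending to zero. This includes all generalised standard maps with
analytic potential. The same holds for the pendulum with vibrating support and
for the two-wave Hamiltonian with equal wave numbers, whatever the ratio of the
amplitudes, and for the spin-orbit problem with eccentricity up to $0.38$.
Nothing is assumed about complex singularities or Stokes constants. The proof
shows that a doubled separatrix, if it occurs for a non-isolated value of $\e$,
can be continued up to the adiabatic limit, where it cannot exist.
\end{abstract}

\section{Introduction}\label{sec:1}

\noindent When an integrable system is perturbed periodically in time, a resonant
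torus breaks up into subharmonic solutions, which are located by Melnikov's method
\cite{Me,GH}. Corsi and Gentile \cite{CG} carried this method to all orders, with
the aim of obtaining statements valid for a given perturbation and not only for a
generic one. Here we pursue the same aim for the next question, which goes back to
Poincar\'e: do the separatrices of these solutions split, so that the perturbed
system is chaotic?

If the perturbation is fixed and its size $\e$ is small, the splitting is
exponentially small \cite{Ne,FS}. Thus no order of perturbation theory can detect it.
Following Lazutkin \cite{La}, one usually continues the separatrices up to their
complex singularities and derives an asymptotic formula
\cite{HMS,DS,Tr,Ge,BFGS,BGM}. This gives very precise information, but it has
three limitations. First, the singularities must be known, so that the general
results concern polynomials or trigonometric polynomials; even a meromorphic
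perturbation needs a study of its own \cite{GS}. Second, the formula proves that there
is a splitting only if a Stokes constant is not zero, and this is usually checked
numerically, or for generic values of further parameters; see \cite{Gu} for a recent
account. Third, nothing is obtained when $\e$ is not small, where one resorts to
computer-assisted proofs for single values of the parameters \cite{GZ}.
An exception is Ushiki's theorem \cite{Us}, which excludes connections between
hyperbolic fixed points of entire diffeomorphisms. It does not apply to period maps
with complex singularities, such as those of forced pendula. To our knowledge no
result is available for an arbitrary analytic potential.

We shall study the equation $\ddot x=\e\,\partial_xW(x,t)$, with $W$ periodic in both
variables. Call a set of positive numbers \emph{thin} if it is finite or consists of
a sequence tending to zero. Our results are as follows.

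\begin{itemize}
\item Let $W=\nu(t)U(x)$, with $U$ analytic and $\nu\ge0$. Then either the equation
is autonomous, or its separatrices split for all $\e$ outside a thin set.
The critical points of $U$ may be degenerate, and $\nu$ may be a measure. Periodic
kicks give the generalised standard maps.

\item For general $W$ the same holds if the action-minimising periodic solution does
not bifurcate as $\e$ varies, and the area enclosed by the separatrices of the frozen
potential $W(\cdot,t)$ depends on $t$.

\item These conditions can be verified for the pendulum with vibrating support, the
two-wave Hamiltonian and the spin-orbit problem, with no smallness assumption on the
time-dependent terms other than a bound on the eccentricity.

\item Let $W=W_0(x)+\mu W_1(x,t)$, where $W_0$ has a unique non-degenerate minimum and
$W_1$ is an arbitrary analytic non-autonomous perturbation. For each fixed small
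$\mu\ne0$ the separatrices split for all $\e$ outside a discrete set. For small $\e$
this extends to all $\mu$ outside a discrete set.
\end{itemize}

In each case the splitting implies positive topological entropy and the existence of
exponentially many subharmonic solutions.

Exceptional values of $\e$ do occur, since the integrable maps of Suris \cite{Su}
belong to the first class. We do not know whether there can be infinitely many.
The method neither locates them nor estimates the size of the splitting. It also
leaves open the case of an arbitrary $W$, because the continuation may stop where the
minimising solution bifurcates.

The idea is to look at large $\e$ in order to learn about small $\e$. A doubled
separatrix is a foliation by ordered solutions. Order provides a priori bounds, which
make the property closed, and it also makes the property locally analytic in $\e$.
Hence it holds either at isolated values or at all values, and the second
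possibility is excluded as $\e\to\infty$. Arnaud, Massetti and Sorrentino \cite{AMS}
used this scheme for invariant tori of twist maps consisting of periodic points; see
also \cite{FiS}. Their theorem does not concern separatrices, and the destruction of
such tori does not imply chaos, as the pendulum shows. The new points here are the
treatment of heteroclinic foliations, including those of degenerate equilibria, and
the verification that the continuation is not obstructed in the above cases. The role
of the frozen area is well known in adiabatic theory \cite{EE}. The passage from
splitting to chaos is a standard variational argument \cite{Ba,An,Ma,BS}, which we
include because we need it for measures.

In Section \ref{sec:2} we fix the setting. In Section \ref{sec:3} we prove the
continuation principle and state the theorems. Section \ref{sec:4} deals with large
$\e$, Section \ref{sec:5} with the classical models and Section \ref{sec:6} with
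arbitrary perturbations. The chaotic solutions are constructed in Appendix \ref{app:A}.

\section{Set-up}\label{sec:2}

\noindent We consider the equation
\begin{equation}\label{eq}
\ddot x=\e\,\partial_xW(x,t)\,\nu,\qquad \e>0,
\end{equation}
in either of the following cases.
\begin{itemize}
\item[(A)] $\nu$ is the Lebesgue measure, and can be omitted. The function $W$ is
continuous and $2\pi$-periodic in $x$ and $t$, and $\partial_xW$ is real analytic.
It may depend analytically on a second parameter $\mu$.
\item[(B)] $W=U(x)$ is a non-constant real analytic $2\pi$-periodic function with
$\min U=0$, and $\nu$ is a non-zero, non-negative, $2\pi$-periodic Radon measure.
We choose the origin of time so that $\nu(\{0\})=0$.
\end{itemize}
We write $\lambda$ for $\e$ or for $(\e,\mu)$. In case (B) the equation holds in the
sense of distributions, and $\dot x$ denotes the right derivative. Picard iteration in
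\[
x(t)=x(0)+t\dot x(0)+\e\int_0^t(t-s)\,\partial_xW(x(s),s)\,\de\nu(s)
\]
shows that solutions are global, are determined by their Cauchy data at any time, and
depend analytically on the data and on $\lambda$. We denote by $\Phi$ the time-$2\pi$ map.
We say that \eqref{eq} is \emph{chaotic} if $\Phi$ has a compact invariant set with
positive topological entropy in the cylinder $\R/2\pi\Z\times\R$ and, for some integer
$q$, the number of fixed points of $\Phi^{qr}$ grows at least exponentially with $r$.

The action of a path on an interval $J=(s,s']$ is
\[
\A(x;J)=\frac12\int_J\dot x^2\,\de t+\e\int_JW(x(t),t)\,\de\nu(t).
\]
Minimisers with fixed endpoints exist and solve \eqref{eq}. The same is true of the
\emph{periodic minimisers}, that is the minimisers of $\A(\cdot\,;(0,2\pi])$ among
$2\pi$-periodic paths. We call their action $\A_0$. In case (A) we shall work in a
connected open set $\U$ of parameters where the following holds.

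\begin{hyp}\label{hyp1}
The periodic minimiser $x_-$ is unique up to the addition of multiples of $2\pi$, and the
operator $L=-\de^2/\de t^2+\e\,\partial_x^2W(x_-(t),t)$ is positive definite on
$2\pi$-periodic functions.
\end{hyp}

We then set $x_+=x_-+2\pi$. By uniqueness and the implicit function theorem, $x_\pm$ are
locally analytic in $\lambda$. In case (B) the periodic minimisers are the zeroes of $U$.
We take for $x_-<x_+$ two consecutive zeroes, and set $\U=(0,\infty)$. In both cases let
\[
\xi_\pm=x_\pm(0),\qquad \Sigma=\{(x,t):x_-(t)\le x\le x_+(t)\}.
\]

\begin{lemma}\label{lem:1}
Let $d\ge0$ solve $\ddot d=d\,\sigma$ on $[t-r,t+r]$, where $\sigma$ is a signed measure of
total variation at most $1/(4r)$. Then $|\dot d(t)|\le 2d(t)/r$.
\end{lemma}

\begin{proof}
Let $m=\max d$. On the whole interval one has $|d(s)-d(t)-\dot d(t)(s-t)|\le m/4$.
Hence $m\le\frac43(d(t)+r|\dot d(t)|)$. Since $d\ge0$ at both endpoints, one has also
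$r|\dot d(t)|\le d(t)+m/4$. The two inequalities give the assertion.
\end{proof}

For $r$ small the lemma applies to the difference of two solutions, and to solutions of
the linearised equation. Thus two solutions which touch without crossing coincide.
Moreover, in a family of ordered solutions the velocity is a Lipschitz function of the
position, with a constant which is locally uniform in $\lambda$.

Let $h(\xi,\eta)+\A_0$ be the least action on $(0,2\pi]$ of a path from $\xi$ to $\eta$.
The function $h$ is locally Lipschitz. The function $V(\xi)=h(\xi,\xi)$ is non-negative,
and in $[\xi_-,\xi_+]$ it vanishes only at the endpoints. Replacing two paths by their
minimum and maximum one finds $h(\xi,\eta)+h(\xi',\eta')\le h(\xi,\eta')+h(\xi',\eta)$
for $\xi\le\xi'$ and $\eta\le\eta'$. Repeated use of this inequality gives
\begin{equation}\label{sort}
\sum_{i=m}^{n-1}h(x_i,x_{i+1})\ge\sum_{i=m}^{n-1}V(x_i)\qquad\hbox{whenever } x_n=x_m .
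\end{equation}
In particular $x_\pm$ minimise the action on every interval. Therefore, if a path has
its endpoints in $\Sigma$, truncating it to $\Sigma$ does not increase its action.

We say that a family of solutions \emph{foliates} a set if each point of the set lies on
exactly one of them; the solutions are then called leaves.

\begin{lemma}\label{lem:2}
If $\Sigma$ is foliated by solutions, each leaf minimises the action on every interval.
\end{lemma}

\begin{proof}
Let $\gamma$ be a minimiser in $\Sigma$ with both endpoints on a given leaf. Label the
leaves by their value at $t=0$. The label of the leaf through $(\gamma(t),t)$ is continuous
in $t$ and takes the same value at the endpoints, so it has an interior extremum. There
$\gamma$ touches a leaf without crossing it. Hence $\gamma$ is that leaf, which must be
the given one.
\end{proof}

We say that the \emph{upper separatrix is doubled} if the interior of $\Sigma$ is foliated by
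solutions asymptotic to $x_-$ as $t\to-\infty$ and to $x_+$ as $t\to+\infty$, and the
foliation is invariant under $t\mapsto t+2\pi$. Its leaves then satisfy $x(t+2\pi)>x(t)$,
and their initial data form an invariant curve of $\Phi$ joining two fixed points.
Otherwise we say that the upper separatrix is \emph{split}. For the lower separatrix one
exchanges $x_-$ and $x_+$. The change $x\mapsto-x$ turns one notion into the other, so we
shall argue only for the upper separatrix.

\begin{prop}\label{prop:1}
If both separatrices are split, then \eqref{eq} is chaotic.
\end{prop}

The proof is given in Appendix \ref{app:A}.

\section{The splitting function and main results}\label{sec:3}

\noindent We first construct the separatrices near $x_\pm$. In case (B) the fixed points
may be parabolic, and the stable manifold theorem is not available.

\begin{lemma}\label{lem:3}
For $\lambda$ in a neighbourhood of any point of $\U$, and for some $\delta>0$, there are
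solutions $x^s(t;\eta,\lambda)$, with $0<\eta<\delta$ and $x^s(0)=\xi_+-\eta$, such that:
\begin{enumerate}
\item for $t\ge0$ they lie below $x_+$ and are strictly decreasing in $\eta$, and they are
asymptotic to $x_+$ as $t\to+\infty$;
\item $x^s(t+2\pi;\eta,\lambda)=x^s(t;\eta',\lambda)$ for some $\eta'<\eta$;
\item $\dot x^s(0;\eta,\lambda)$ is analytic in $(\eta,\lambda)$;
\item if the upper separatrix is doubled at $\lambda$, they are among its leaves.
\end{enumerate}
Symmetrically, there are solutions $x^u(t;\eta,\lambda)$, with $x^u(0)=\xi_-+\eta$, which
have the corresponding properties for $t\le0$.
\end{lemma}

\begin{proof}
In case (A), as $L$ is positive definite, the equation $Lz=0$ has solutions
$e^{\pm\kappa t}p_\pm(t)$, with $\kappa>0$ and $p_\pm$ positive and periodic \cite{MW}.
So the fixed point of $\Phi$ given by $x_+$ is hyperbolic, with positive multipliers.
Its local stable manifold is a graph over $x$, analytic also in $\lambda$. This gives
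2 and 3. The positivity of $p_-$ gives the ordering in 1 for $0\le t\le2\pi$, and 2 extends
it to $t\ge0$. A leaf through $\xi_+-\eta$ satisfies $\xi_+-\eta\le x(2\pi k)<\xi_+$ for
$k\ge0$. By Lemma \ref{lem:1} its forward orbit stays near the fixed point, and 4 follows.

In case (B) put $y=x_+-x$. Then $\ddot y=\e g(y)\nu$, where $g(y)=cy^m+O(y^{m+1})$ with
$c>0$ and $m$ odd. Fix $\delta_1$ so small that $g$ is increasing on $[-\delta_1,\delta_1]$
and that on $(0,\delta_1]$ one has $g'\ge c/2$ if $m=1$, and $yg'\ge2g$ if $m>1$.
Extend $g$ outside this interval as an increasing function. Minimising the resulting convex
action with $y(0)=\eta<\delta_1$ and $y(R)=0$, and letting $R\to\infty$, we obtain a solution
with $0\le y\le\eta$ for $t\ge0$.

If $d$ is the difference of two solutions with values in $[-\delta_1,\delta_1]$ for $t\ge0$,
then $|d|$ is convex and bounded, hence non-increasing. So $d$ cannot vanish at any time
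unless it vanishes identically. It follows that $y$ is unique, positive, non-increasing in
$t$ and strictly increasing in $\eta$. Since $\nu$ has positive mass in each period,
$y(2\pi)<\eta$ and $y\to0$. This proves 1 and 2. By Lemma \ref{lem:1}, a leaf with
$y(0)=\eta$ satisfies $0<y\le C\eta$ for $t\ge0$. So 4 follows from uniqueness if
$\delta<\delta_1/C$.

To prove 3, fix $(\bar\eta,\bar\e)$ and let $\bar y$ be the corresponding solution. Set
\[
\bar L=-\frac{\de^2}{\de t^2}+\bar\e g'(\bar y)\nu,\qquad
(p,\rho)=\begin{cases}(1,1),&m=1,\\ (\bar y,g(\bar y)),&m>1.\end{cases}
\]
By the choice of $\delta_1$ one has $\bar Lp\ge c_1\rho\,\nu$ for some $c_1>0$; indeed
$\bar L\bar y=\bar\e(\bar yg'(\bar y)-g(\bar y))\nu$. Let $\phi$ be bounded and continuous on
$[0,\infty)$. Solving on $[0,R]$ with $z(R)=0$ and using the maximum principle, we see that
the problem $\bar Lz=\rho\phi\,\nu$, $z(0)=\zeta$, has a solution with
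\[
\|z/p\|_\infty\le\|\phi\|_\infty/c_1+|\zeta|/p(0).
\]
It is the only bounded solution, by the convexity argument used above.
For $y=\bar y+pw$ the equation reads $\bar L(pw)=\rho\phi\,\nu$, with
\[
\phi=-\frac{\e g(\bar y+pw)-\bar\e g(\bar y)-\bar\e g'(\bar y)pw}{\rho}.
\]
This is an analytic function of $(w,\e)$ near $(0,\bar\e)$, in the sup norm, and it is
$O(|\e-\bar\e|+\|w\|_\infty^2)$. For $m>1$ this is because $g(\bar y(1+w))/g(\bar y)$ is
holomorphic and bounded for small $|w|$, uniformly in $\bar y$. The implicit function theorem
yields a solution $w$ analytic in $(\eta,\e)$. By uniqueness $\bar y+pw$ is the solution
constructed above, and 3 follows.
\end{proof}

Let $Z\subset\U$ be the set of parameters for which the upper separatrix is doubled.

\begin{prop}\label{prop:2}
The set $Z$ is closed in $\U$, and near each of its points it is the common zero set of a
family of analytic functions. Consequently, either $Z=\U$ or $Z$ has empty interior.
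If $\U$ is an interval, either $Z=\U$ or $Z$ has no accumulation point in $\U$.
\end{prop}

\begin{proof}
Let $\lambda_n\in Z$ tend to $\lambda\in\U$. By Lemma \ref{lem:1} the initial data of the
leaves form uniformly Lipschitz graphs, and a subsequence converges to a graph invariant
under $\Phi$. The solutions starting on it are weakly ordered, hence strictly ordered.
So they foliate $\Sigma$, and they satisfy $x(t+2\pi)\ge x(t)$.

No interior leaf is periodic. Indeed such a leaf would have action per period larger than
$\A_0$. On a long interval it would be cheaper to go to $x_-$, follow it and come back,
contrary to Lemma \ref{lem:2}. Hence all interior leaves go from $x_-$ to $x_+$, and
$\lambda\in Z$.

Now let $\lambda_0\in Z$. Choose $K=[\eta_1,\eta_2]\subset(0,\delta)$ and an integer $N$ such
that, for $\lambda=\lambda_0$ and $\eta\in K$,
\begin{equation}\label{open}
\begin{gathered}
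x^u(-2\pi;\eta_2,\lambda)>\xi_-+\eta_1,\qquad
0<\xi_+-x^u(2\pi N;\eta,\lambda)<\delta,\\
\partial_\eta x^u(t;\eta,\lambda)>0\quad\hbox{for }0\le t\le2\pi N .
\end{gathered}
\end{equation}
The last condition holds because the leaves are ordered: $\partial_\eta x^u$ is a non-negative,
non-trivial solution of the linearised equation, so it is positive by Lemma \ref{lem:1}.
By compactness \eqref{open} persists for $\lambda$ near $\lambda_0$. There we define the
\emph{splitting function}
\[
M(\eta,\lambda)=\dot x^u(2\pi N;\eta,\lambda)
-\dot x^s\bigl(0;\xi_+-x^u(2\pi N;\eta,\lambda),\lambda\bigr),\qquad\eta\in K,
\]
which is analytic. If $\lambda\in Z$, then $M(\cdot,\lambda)=0$ by item 4 of Lemma \ref{lem:3}.

Conversely, suppose $M(\cdot,\lambda)=0$. Then the solutions $x^u(\cdot\,;\eta,\lambda)$,
$\eta\in K$, go from $x_-$ to $x_+$. They are strictly ordered at all times, by \eqref{open}
and item 1 of Lemma \ref{lem:3}. Put $y=x^u(\cdot\,;\eta_2,\lambda)$. By item 2 and \eqref{open},
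$y(\cdot-2\pi)=x^u(\cdot\,;\eta_3,\lambda)$ with $\eta_1<\eta_3<\eta_2$. The solutions with
$\eta_3<\eta\le\eta_2$ foliate the region between $y(\cdot-2\pi)$ and $y$. The translates
$y(\cdot+2\pi k)$ increase with $k$ from $x_-$ to $x_+$. So the translates of this family
foliate the interior of $\Sigma$, and $\lambda\in Z$.

By the identity theorem, the interior of $Z$ is closed in $\U$. If $\U$ is an interval, the set
of accumulation points of $Z$ is both open and closed in $\U$. This gives the last two assertions.
\end{proof}

We can now state the results. In all of them chaos follows from the splitting, by
Proposition \ref{prop:1}.

\begin{teo}\label{thm:1}
Consider the equation $\ddot x=\e U'(x)\nu$ in case (B). If $\nu$ is not a multiple of the
Lebesgue measure, then for all $\e>0$ outside a thin set both separatrices are split and the
equation is chaotic.
\end{teo}

The thin set can be non-empty. Take $\nu=(2\pi)^{-1}\sum_k\delta_{\pi+2\pi k}$. Then the positions
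at the kicks satisfy
\begin{equation}\label{map}
x_{k+1}-2x_k+x_{k-1}=\e U'(x_k).
\end{equation}
If $f(x)=x+\frac12(1-\cos x)$ and $U(x)=\int_{f^{-1}(x)}^x(f(s)-x)\,\de s$, the orbits of $f$
solve \eqref{map} for $\e=1$ and form a doubled separatrix.

In case (A) we normalise $W$, by adding a function of $t$, so that $\min_xW(x,t)=0$. We set
\[
S(t)=\int_0^{2\pi}\sqrt{2W(x,t)}\,\de x .
\]

\begin{hyp}\label{hyp2}
One has $\A_0=o(\sqrt\e)$ as $\e\to\infty$. There are times $t_1,t_2$ such that each
$W(\cdot,t_j)$ has exactly one zero modulo $2\pi$, and $S(t_1)\neq S(t_2)$.
\end{hyp}

\begin{teo}\label{thm:2}
In case (A), assume Hypothesis \ref{hyp1} for all $\e>0$ and Hypothesis \ref{hyp2}. Then for
all $\e>0$ outside a thin set both separatrices are split and the equation is chaotic.
\end{teo}

\begin{teo}\label{thm:3}
The following equations, whose data are real analytic and $2\pi$-periodic, are chaotic for all
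$\e>0$ outside a thin set.
\begin{enumerate}
\item $\ddot x=\e\,(u_1(t)\sin x-u_2(t)\cos x)$, where $u_1\ge0$, $u_1\not\equiv0$, and the
modulus of $u=u_1+iu_2$ is not constant.
\item $\ddot x=\e\,a(t)U'(x)$, where $a$ and $U$ are even, $a$ is strictly decreasing on $[0,\pi]$
and $U$ is strictly increasing on $[0,\pi]$. The function $a$ may change sign.
\end{enumerate}
\end{teo}

\begin{cor}\label{cor}
Each of the following systems is chaotic for all $\e>0$ outside a thin set:
\begin{itemize}
\item the generalised standard map \eqref{map}, for every non-constant analytic periodic $U$;
\item the pendulum with vibrating support $\ddot x=\e(a_0+b\cos t)\sin x$, for every $a_0\in\R$
and $b\ne0$;
\item the two-wave system $\ddot x=-\e(\sin x+\mu\sin(x-t))$, for every $\mu\ne0$;
\item the spin-orbit equation $\ddot\theta=-\e\,r(t)^{-3}\sin(2\theta-2f(t))$, where $r$ and $f$
are the radius and true anomaly of a Keplerian orbit with period $2\pi$, semi-major axis $1$ and
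eccentricity $0<e\le0.38$.
\end{itemize}
\end{cor}

\begin{teo}\label{thm:4}
Let $W=W_0(x)+\mu W_1(x,t)$ be real analytic and $2\pi$-periodic in $x$ and $t$. Assume that $W_0$
attains its minimum at a single point modulo $2\pi$, with $W_0''>0$ there, that $W_1$ has zero
average in $t$, and that $\partial_xW_1\not\equiv0$.
\begin{enumerate}
\item There is $\mu_0>0$ such that, for every $0<|\mu|<\mu_0$, both separatrices are split and the
equation is chaotic for all $\e$ outside a discrete subset of $(0,\infty)$.
\item For every $\mu$ outside a discrete subset of $\R$ there is $\e_0(\mu)>0$ such that the same
holds for all $\e\in(0,\e_0(\mu))$ outside a discrete subset.
\end{enumerate}
\end{teo}

\section{The adiabatic limit and proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:4}

\noindent By Proposition \ref{prop:2}, it suffices to show that $Z$ is bounded: then it has no
accumulation point in $(0,\infty)$, and so it is thin. Thus we suppose that the upper separatrix is
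doubled along a sequence $\e_n\to\infty$, and we seek a contradiction.

Let $v(x,t)$ be the velocity of the leaf through $(x,t)$, and set
\[
A=\int_{x_-(t)}^{x_+(t)}v(x,t)\,\de x .
\]
This quantity does not depend on $t$. Indeed, if $x(t,\xi)$ is the leaf with initial position $\xi$,
then $A=\int\dot x\,\partial_\xi x\,\de\xi$. The derivative of this integral is the difference between
the values of $\frac12\dot x^2\de t+\e W\de\nu$ on $x_+$ and on $x_-$, which is zero in both cases
(A) and (B). We write $A_n$ for the value of $A$ at $\e_n$.

Fix $t_0$ and put $t=t_0+\tau/\sqrt{\e_n}$. The equation becomes $x''=\partial_xW\,\nu_n$, where
$\nu_n(E)=\sqrt{\e_n}\,\nu(t_0+E/\sqrt{\e_n})$, and the action is divided by $\sqrt{\e_n}$.

\begin{lemma}\label{lem:4}
Assume that $\nu_n$ converges vaguely to $a\,\de\tau$, with $0\le a<\infty$. Assume also that the
rescaled $x_\pm$ converge locally uniformly to two consecutive zeroes $\zeta_\pm$ of $W(\cdot,t_0)$. Then
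\[
\lim_{n\to\infty}\frac{|A_n|}{\sqrt{\e_n}}=\int_{\zeta_-}^{\zeta_+}\sqrt{2aW(x,t_0)}\,\de x .
\]
\end{lemma}

\begin{proof}
On $|\tau|\le1$ the rescaled leaves are uniformly bounded, and so is the total mass of their second
derivatives. Hence the rescaled velocities $v(\cdot,t_0)/\sqrt{\e_n}$ are uniformly bounded.
By Lemma \ref{lem:1} they are uniformly Lipschitz. Let $w$ be the limit of a subsequence. The leaves
converge, locally uniformly with their derivatives, to the solutions of $x''=a\,\partial_xW(x,t_0)$
with initial data on the graph of $w$.

Compare a leaf on $[-R,R]$ with the path which goes to $\zeta_-$ in unit time, rests there, and
returns in unit time. By Lemma \ref{lem:2}, the action of the limit solution on $[-R,R]$ is bounded
independently of $R$. Its Lagrangian $\frac12x'^2+aW$ is at least the absolute value of its energy
$\frac12x'^2-aW$, which is constant. So the energy is zero, that is $w^2=2aW(\cdot,t_0)$.
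If $a>0$, the continuous function $w$ has no zero in $(\zeta_-,\zeta_+)$, so it has constant sign.
In all cases $|\int w\,\de x|$ equals the stated integral, for every subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Here $a=1$. The rescaled action of $x_-$ over one period is $\A_0/\sqrt{\e_n}$, which tends to zero.
So at $t_0=t_j$ the rescaled $x_-$ converges modulo $2\pi$, locally uniformly, to the zero of
$W(\cdot,t_j)$. By Lemma \ref{lem:4}, $|A_n|/\sqrt{\e_n}$ tends both to $S(t_1)$ and to $S(t_2)$,
contrary to Hypothesis \ref{hyp2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $a(t)$ be the density of the absolutely continuous part of $\nu$. By Lebesgue's differentiation
theorem, $\nu_n\to a(t_0)\,\de\tau$ for almost every $t_0$; call these times regular.
Lemma \ref{lem:4} shows that $\sqrt{a(t_0)}\int_{x_-}^{x_+}\sqrt{2U}\,\de x$ is the same at all regular
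times. So $a$ is constant almost everywhere.

It follows that $\nu$ has a non-zero singular part. Hence there is $t_*$ with
$\nu([t_*-r,t_*+r])/r\to\infty$ as $r\to0$. Take regular times $s<t_*<s'$, and the leaf $x$ with
$x(t_*)=(x_-+x_+)/2$. Compare it on $(s,s']$ with the path which reaches $x_-$ in time $\e_n^{-1/2}$,
rests there, and returns in time $\e_n^{-1/2}$. We find $\A(x;(s,s'])\le C\sqrt{\e_n}$.

The kinetic term then gives $|x(t)-x(t_*)|^2\le2C\sqrt{\e_n}\,|t-t_*|$. So there is $c>0$ such that
$U(x(t))\ge c$ for $|t-t_*|\le r_n:=c/\sqrt{\e_n}$. The potential term now gives
$c\,\e_n\,\nu([t_*-r_n,t_*+r_n])\le C\sqrt{\e_n}$. Thus $\nu([t_*-r_n,t_*+r_n])/r_n$ is bounded,
contrary to the choice of $t_*$.
\end{proof}

\section{Uniqueness of the minimiser and proof of Theorem \ref{thm:3}}\label{sec:5}

\noindent We shall use the following criterion. If a periodic function $z\ge0$ satisfies $Lz\ge0$ and
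$Lz\not\equiv0$, then $L$ is positive definite, as one sees by integrating $Lz$ against the positive
ground state of $L$. Moreover $z>0$, by the strong maximum principle.

The first lemma is a one-dimensional counterpart of the uniqueness of harmonic maps into a
hemisphere \cite{JK}.

\begin{lemma}\label{lem:5}
In case 1 of Theorem \ref{thm:3}, the potential $W=|u|-u_1\cos x-u_2\sin x$ satisfies Hypothesis
\ref{hyp1} for all $\e>0$, and Hypothesis \ref{hyp2}.
\end{lemma}

\begin{proof}
Let $x$ be a periodic minimiser and put $\tilde x=\arcsin(\sin x)$. Then $\tilde x$ has the same kinetic
energy and the same sine as $x$, while $\cos\tilde x=|\cos x|$. As $u_1\ge0$, also $\tilde x$ is a
minimiser, hence a solution. For the operator $L$ along $\tilde x$, a direct computation gives
\[
L(\cos\tilde x)=\dot{\tilde x}^2\cos\tilde x+\e u_1 .
\]
By the criterion, $L$ is positive definite and $\cos\tilde x>0$. So $\cos x$ has constant sign.
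This sign is positive, since otherwise $\tilde x$ would have smaller action than $x$. Thus, modulo
$2\pi$, every minimiser takes values in $(-\pi/2,\pi/2)$. In the variable $y=\sin x$ the Lagrangian is
\[
\frac{\dot y^2}{2(1-y^2)}+\e\Bigl(|u|-u_1\sqrt{1-y^2}-u_2y\Bigr).
\]
The first term is convex in $(y,\dot y)$, because $1-y^2$ is positive and concave. The second is
strictly convex in $y$ for all but finitely many $t$ in a period. So the minimiser is unique.

The frozen potential vanishes at $\arg u(t)\in[-\pi/2,\pi/2]$. This function has bounded derivative
between the zeroes of $u$, and near such a zero $t_*$ one has $W=O(|t-t_*|)$. Interpolating it linearly
on intervals of length $\e^{-1/3}$ around the zeroes, we get $\A_0=O(\e^{1/3})$. Finally
$S(t)=8\sqrt{|u(t)|}$ is not constant on the set where $u\ne0$.
\end{proof}

In case 2, if $a$ does not change sign, Theorem \ref{thm:1} applies to $\pm a$ and $\pm U$, after adding
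a constant to the potential. Otherwise we pass to the resonance with rotation number $1$, by setting
$x=t+y$.

\begin{lemma}\label{lem:6}
In case 2 of Theorem \ref{thm:3}, suppose that $a$ changes sign. Then the potential
$W(y,t)=a(t)U(y+t)-\min_xa(t)U(x)$ satisfies Hypothesis \ref{hyp1} for all $\e>0$, and
Hypothesis \ref{hyp2}.
\end{lemma}

\begin{proof}
Periodic minimisers $y$ correspond to minimisers of $\int_0^{2\pi}(\frac12\dot x^2+\e aU(x))\,\de t$ among
paths with $x(t+2\pi)=x(t)+2\pi$. Let $x$ be one of them. The function $\rho=\arccos(\cos x)$ is periodic
and takes both values $0$ and $\pi$. Moreover $|\dot\rho|=|\dot x|$ and $U(\rho)=U(x)$. Let $\rho^*$ be its
rearrangement on the circle which is even and non-decreasing on $[0,\pi]$. The inequalities of
P\'olya--Szeg\H{o} and Hardy--Littlewood \cite{Ka} give
\[
\int\dot\rho^{*2}\,\de t\le\int\dot\rho^2\,\de t,\qquad
\int aU(\rho^*)\,\de t\le\int aU(\rho)\,\de t .
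\]
Since $a$ and $U$ are strictly monotone on $[0,\pi]$, equality in the second forces the sublevel sets of
$\rho$ to be intervals centred at $0$, that is $\rho=\rho^*$.

Let $x^*$ be the odd admissible path equal to $\rho^*$ on $[0,\pi]$. Its action is at most that of $x$.
So $x^*$ is a minimiser and $\rho=\rho^*$; in particular $x(0)\in2\pi\Z$. Two minimisers which meet
coincide, because their minimum and maximum are minimisers which touch without crossing. Hence the
minimiser is unique modulo $2\pi$, and equals $x^*$. It is odd, non-decreasing, and maps $[0,\pi]$ onto
itself. Differentiating the equation we obtain
\[
L\dot x=-\e\,\dot a(t)\,U'(x(t))\ge0,
\]
and the right-hand side is not identically zero. By the criterion $L$ is positive definite.

Let $\pm t_*$ be the zeroes of $a$ in $(-\pi,\pi)$. Consider the admissible path equal to $0$ on
$(-t_*,t_*)$ and to $\pi$ on $(t_*,2\pi-t_*)$, with its jumps interpolated linearly on intervals of length
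$\e^{-1/3}$. It gives $\A_0=O(\e^{1/3})$. For $|t|<t_*$ the frozen potential has one zero modulo $2\pi$,
and $S(t)$ is a positive multiple of $\sqrt{a(t)}$, which is not constant.
\end{proof}

Theorem \ref{thm:3} now follows from Theorems \ref{thm:1} and \ref{thm:2}.

\begin{proof}[Proof of Corollary \ref{cor}]
The map \eqref{map} is covered by Theorem \ref{thm:1}. For the pendulum we can assume $b>0$, by shifting
time, and apply case 2 with $U=-\cos x$.

After the shift $x\mapsto x+\pi$, the two-wave system is in case 1 with $u=1+\mu e^{it}$, if $|\mu|\le1$.
If $|\mu|>1$ we use the variable $x-t$, shifted by $\pi$ if $\mu<0$, and get $u=\pm(\mu+e^{-it})$ with
positive real part.

In the spin-orbit equation the variable $x=2\theta-2t+\pi$ gives case 1 with $u=2r^{-3}e^{2i(f-t)}$,
provided $|f-t|<\pi/4$. If $E$ is the eccentric anomaly and $\beta=e/(1+\sqrt{1-e^2})$, then
\[
f-t=2\arctan\frac{\beta\sin E}{1-\beta\cos E}+e\sin E .
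\]
Hence $|f-t|\le2\arcsin\beta+e<0.78<\pi/4$ for $e\le0.38$.
\end{proof}

\section{Arbitrary perturbations and proof of Theorem \ref{thm:4}}\label{sec:6}

\noindent We can assume that the minimum of $W_0$ is at $x=0$.

\begin{lemma}\label{lem:7}
Hypothesis \ref{hyp1} holds in a strip $\e>0$, $|\mu|<\mu_1$. For each $R>0$ it holds also in a rectangle
$0<\e<\e_R$, $|\mu|<R$.
\end{lemma}

\begin{proof}
Choose $0<r<r_1<1$ such that $W_0''>0$ on $[-r_1,r_1]$ and
$\max_{[-r,r]}W_0<\min_{[r_1,2\pi-r_1]}W_0$. For small $|\mu|$ the same holds for $W(\cdot,t)$, and
$\pm\partial_xW(\pm r,t)>0$, for all $t$. Let $P$ be the continuous $2\pi$-periodic function which is the
identity on $[-r,r]$, is constant on $[r,r_1]$ and on $[-r_1,-r]$, and is affine on $[r_1,2\pi-r_1]$.
Then $P$ is $1$-Lipschitz and $W(P(x),t)\le W(x,t)$, with strict inequality outside $[-r,r]+2\pi\Z$.
So, modulo $2\pi$, periodic minimisers take values in $[-r,r]$. There $\partial_x^2W>0$, and the first
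assertion follows.

Now let $|\mu|<R$ and let $x$ be a periodic minimiser, with mean value $\bar x$. As $\ddot x=O(\e)$, we have
$x-\bar x=O(\e)$. Comparing $x$ with the constant $0$, and using that $W_1$ has zero average, we find
$W_0(\bar x)\le W_0(0)+O(\e)$. Hence $\|x\|_\infty\le C\sqrt\e$ modulo $2\pi$. Along any periodic path in
this ball, $\partial_x^2W$ is bounded and, for small $\e$, has average at least $W_0''(0)/2$.
By the Poincar\'e inequality the second variation is then positive definite throughout the ball, for
small $\e$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Let $\U$ be the union of the strip and of the rectangles of Lemma \ref{lem:7}. It is open and connected,
and its section at each fixed $\mu$ is an interval $(0,\e_0(\mu))$, with $\e_0(\mu)=\infty$ for $|\mu|<\mu_1$.

We first check that $Z\ne\U$. Let $\gamma(\tau)$ be a solution of $\gamma''=W_0'(\gamma)$ going from $0$ to
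$2\pi$. The first order Melnikov potential with respect to $\mu$ is
\[
\int_\R\bigl[W_1(\gamma(\sqrt\e s),s+t_0)-W_1(0,s+t_0)\bigr]\,\de s .
\]
If it is not constant in $t_0$, the separatrix is split for that $\e$ and for small $\mu\ne0$ \cite{Me,GH}.
For some $j\ne0$ the Fourier coefficient $W_{1,j}(x)$ of $W_1$ with respect to $t$ is not constant. The $j$-th
Fourier coefficient of the Melnikov potential is
\[
\frac1{\sqrt\e}\int_\R\bigl[W_{1,j}(\gamma(\tau))-W_{1,j}(0)\bigr]e^{ij\tau/\sqrt\e}\,\de\tau .
\]
The function in brackets is non-zero and decays exponentially. So its Fourier transform is analytic and
non-zero, and the coefficient does not vanish for some $\e>0$. Thus $Z\neq\U$, and $Z$ has empty interior by
Proposition \ref{prop:2}.

Let $\Xi$ be the set of $\mu$ such that $Z$ contains the whole section $(0,\e_0(\mu))\times\{\mu\}$. Suppose that
$\Xi$ has an accumulation point in $(-R,R)$. Apply Proposition \ref{prop:2} to the one-parameter family
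$|\mu|<R$, for each fixed $\e<\e_R$. It follows that $Z$ contains the whole rectangle, which is impossible.
So $\Xi$ has no accumulation point in $\R$.

For $\mu\notin\Xi$, Proposition \ref{prop:2} applied to the section shows that the doubled values of $\e$ form a
discrete set. Together with the same argument for the lower separatrix, this proves 2. To obtain 1, choose
$\mu_0\le\mu_1$ so that neither of the two sets $\Xi$ has a point with $0<|\mu|<\mu_0$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:1}}\label{app:A}

\noindent A \emph{chain} is a sequence $x_m,\dots,x_n$ in $[\xi_-,\xi_+]$, and its \emph{cost} is
$H(x_m,\dots,x_n)=\sum h(x_i,x_{i+1})$. To a chain we associate a path in $\Sigma$ with $x(2\pi i)=x_i$, by joining
its points with minimisers. Let $C$ be a Lipschitz constant for $h$ on $[\xi_-,\xi_+]^2$. By \eqref{sort},
\begin{equation}\label{lower}
H(x_m,\dots,x_n)\ge\sum_{i=m}^{n-1}V(x_i)-C|x_n-x_m| .
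\end{equation}
Let $c^\uparrow$ be the infimum of the costs of chains from $\xi_-$ to $\xi_+$. Let $c^\uparrow+B^\uparrow(\xi)$ be
the infimum over those which pass through $\xi$; thus $B^\uparrow$ is the Peierls barrier. Define $c^\downarrow$ and
$B^\downarrow$ similarly for chains from $\xi_+$ to $\xi_-$.

\begin{lemma}\label{lem:8}
If $B^\uparrow$ vanishes identically, the upper separatrix is doubled.
\end{lemma}

\begin{proof}
Let $D_-(x)$ be the infimum of the costs from $\xi_-$ to $x$, and $D_+(x)$ that from $x$ to $\xi_+$. Both functions
are Lipschitz. Given $\xi\in(\xi_-,\xi_+)$, take chains from $\xi_-$ to $\xi_+$ with $x_0=\xi$ whose costs tend to
$c^\uparrow$, and extend them by constants. A subsequence converges pointwise to a sequence such that
\begin{equation}\label{opt}
D_-(x_m)+H(x_m,\dots,x_n)+D_+(x_n)=c^\uparrow\qquad\hbox{for all }m<n .
\end{equation}
Its path minimises the action on each interval, so it is a solution.

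By \eqref{lower} one has $\sum V(x_i)<\infty$, so $x_i$ accumulates only at $\xi_\pm$. If $x_n\to\xi_-$ along a
sequence $n\to+\infty$, then \eqref{opt} with $m=0$ and \eqref{sort} give $V(\xi)+c^\uparrow\le c^\uparrow$, which is
false. So $x_n\to\xi_+$ as $n\to+\infty$, and likewise $x_n\to\xi_-$ as $n\to-\infty$.

The family of non-periodic solutions in $\Sigma$ satisfying \eqref{opt} is invariant under $t\mapsto t+2\pi$.
Suppose that two of them meet. Exchanging their tails gives two paths for which the left-hand sides of \eqref{opt},
written with their actions, add up to $2c^\uparrow$. As each is at least $c^\uparrow$, both paths are minimisers,
hence solutions, and the two original solutions coincide. So the family is ordered and has one member through each
interior point at $t=0$. By Lemma \ref{lem:1} this member depends continuously on the point, and the family foliates
the interior of $\Sigma$.
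\end{proof}

Now assume that both separatrices are split. Then there are $\xi^\uparrow,\xi^\downarrow\in(\xi_-,\xi_+)$ and
$\kappa>0$ such that $B^\uparrow(\xi^\uparrow)$, $B^\downarrow(\xi^\downarrow)$, $V(\xi^\uparrow)$ and
$V(\xi^\downarrow)$ are all at least $\kappa$. Fix $\delta>0$ smaller than $\kappa/(8C)$ and than the distances of
$\xi^\uparrow,\xi^\downarrow$ from $\xi_\pm$. Fix $\ell$ such that there are chains of $\ell$ steps from $\xi_-$ to $\xi_+$
and from $\xi_+$ to $\xi_-$, with costs less than $c^\uparrow+\kappa/2$ and $c^\downarrow+\kappa/2$ respectively.

For a large integer $N$ consider the blocks $I_k=\{i:|i-4kN|\le N\}$. Given a non-constant sequence of signs $\sigma_k$
with period $r$, we impose for $i\in I_k$ the constraints
\[
\begin{array}{lll}
\sigma_k=+:&x_i\ge\xi^\uparrow\ \hbox{ if }i\le4kN,\quad&x_i\ge\xi^\downarrow\ \hbox{ if }i>4kN,\\[1mm]
\sigma_k=-:&x_i\le\xi^\downarrow\ \hbox{ if }i\le4kN,&x_i\le\xi^\uparrow\ \hbox{ if }i>4kN .
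\end{array}
\]
Let $(x_i)$ minimise the cost over one period among the $4rN$-periodic sequences in $[\xi_-,\xi_+]$ which satisfy them.

In any window of $4N$ steps we can replace the interior points by $\xi_{\sigma_k}$, where $I_k$ is the nearest block.
Hence the cost of the window is at most $4\max|h|$. Call an index \emph{good} if $x_i$ is within $\delta$ of $\xi_-$ or
$\xi_+$. By \eqref{lower} there is $n_0$, independent of $N$ and $\sigma$, such that among any $4N$ consecutive indices
fewer than $n_0$ are not good. We fix $N>\ell+n_0$. At a good index of $I_k$, the constraint forces $x_i$ to be near
$\xi_{\sigma_k}$.

We claim that no constraint holds with equality. The four cases are symmetric, so suppose that $\sigma_k=+$ and
$x_i=\xi^\uparrow$ for some $i\in I_k$ with $i\le4kN$. Choose a good index $n$ with $4kN<n\le4kN+n_0$; then $x_n$ is near
$\xi_+$. Choose a good index $m$ with $\ell<\min I_k-m\le\ell+n_0$; it lies between $I_{k-1}$ and $I_k$.

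Put $c=c^\uparrow$ if $x_m$ is near $\xi_-$, and $c=0$ if it is near $\xi_+$. Moving the endpoints to $\xi_\pm$, and using
the definition of $B^\uparrow$ or \eqref{sort}, we find
\[
H(x_m,\dots,x_n)\ge c+\kappa-2C\delta .
\]
On the other hand we can go from $x_m$ to $\xi_+$ in $\ell$ steps, remain there, and end at $x_n$. This respects the
constraints and costs at most $c+\kappa/2+2C\delta$, which is smaller. The claim follows.

A small periodic perturbation of the corresponding path, truncated to $\Sigma$, therefore still satisfies the constraints.
So the path is a local minimiser of the action, hence a periodic solution, and it lies in the interior of $\Sigma$.
If two sequences of signs differ at $k$, the two solutions have a common good index in $I_k$, and there they are near
different endpoints. Thus $\Phi^{4rN}$ has at least $2^r-2$ fixed points, whose orbits are uniformly separated.

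These points belong to the invariant set of initial data whose solutions stay in $\Sigma$, which is compact by
Lemma \ref{lem:1}. Its topological entropy is therefore at least $(\log2)/(4N)$. The projection of this set to the cylinder
is finite-to-one, so it preserves the entropy. This completes the proof.\qed

\end{document}
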